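\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bK}{\mathbf K}
\newcommand{\bH}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\hol}{\mathrm{hol}}

\title{On localized $K$-theory and Chern--Simons classes of canonical extensions}
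\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chern--Simons classes are secondary invariants of a flat bundle. On a projective manifold they lift the Chern classes in Deligne cohomology, and Reznikov showed that all of them except the first are torsion. Iyer and Simpson asked for the same result for the canonical extension of a flat bundle across a normal crossing divisor, and obtained it when the divisor is smooth. In this paper, we prove it for every simple normal crossing divisor in a compact K\"ahler manifold. The proof localizes the $K$-theory of local systems along the base of the torus fibration at infinity. For projective manifolds we deduce the parabolic form of Reznikov's theorem, and extend it to arbitrary local monodromy.
\end{abstract}

\section{Introduction}

A holomorphic vector bundle $E$ on a compact K\"ahler manifold $X$ has Chern classes $c_p^{\cD}(E)$ in the Deligne cohomology $H^{2p}_{\cD}(X,\Z(p))$. They record the topological Chern classes together with their Abel--Jacobi invariants. In \cite{Re}, Reznikov proved a conjecture of Bloch \cite{Bl} on these classes: if $X$ is projective and $E$ is flat, then
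\begin{equation}\label{eq:reznikov}
c_p^{\cD}(E)\ \text{ is torsion for every } p\geq 2.
\end{equation}

Behind this statement there is a secondary invariant. A flat bundle has Chern--Simons classes in $H^{2p-1}(X;\C/\Z(p))$, which lift $c^{\cD}_p(E)$ (cf.\ \cite{CS,DHZ}). They come from the class of the monodromy representation in the cohomology theory defined by the algebraic $K$-theory of $\C$. Reznikov showed that these lifts are already torsion.

Flat bundles in algebraic geometry usually have singularities. Let $D\subset X$ be a simple normal crossing divisor, let $U=X\setminus D$, and let $\rho:\pi_1(U)\to\GL_r(\C)$ have unipotent local monodromy along $D$. The flat bundle of $\rho$ has a canonical extension $E_\rho$ to $X$, due to Deligne. It is not flat in general, so Reznikov's theorem does not apply to it. Iyer and Simpson \cite{IS1,IS2,IS3} posed the problem of proving \eqref{eq:reznikov} for $E_\rho$, and more generally for the parabolic bundle of a logarithmic connection with rational residues. They solved it when $D$ is smooth and irreducible and the local monodromy is unipotent \cite{IS2}, and when the local monodromy has finite order \cite{IS3}.

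We solve this problem in general, using an idea from the work of Liu and Wang \cite{LW} on higher rho invariants of fibered manifolds. They lift a secondary invariant to an auxiliary $K$-theory which is localized along the base. That theory has Mayer--Vietoris sequences over the base, so it can be studied where the fibration is a product. In our situation $U$ is homotopy equivalent to the real oriented blow-up of $X$ along $D$, which maps to $X$ with tori of varying dimension as fibers. For a field or a Dedekind domain $A$, we localize along $X$ the algebraic $K$-theory of local systems of $A$-modules that are unipotent on these tori. We obtain a group $K_{L,A}(X,D)$ and a map
\[
\phi:K_A(X)=[X,K_0(A)\times B\GL(A)^+]\longrightarrow K_{L,A}(X,D),
\]
and we show that $\phi$ is an isomorphism. Thus a representation $\rho$ over $A$ with unipotent local monodromy has a canonical class $\kappa(\rho)\in K_A(X)$, although $\rho$ is only defined on $U$. Over a number field this class is determined, up to torsion, by the rank and the determinant. Note that $\det\rho$ extends to a local system on $X$.

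\begin{theorem}\label{thm:main1}
Let $X$ be a compact connected K\"ahler manifold, $D$ a simple normal crossing divisor, and $F$ a number field. If $\rho:\pi_1(X\setminus D)\to \GL_r(F)$ has unipotent local monodromy, then
\[
\kappa(\rho)-[\det\rho]-(r-1)
\]
is a torsion element of $K_F(X)$.
\end{theorem}

For complex representations, the class $\kappa(\rho)$ defines extended Chern--Simons classes $\hat c_p(\rho)\in H^{2p-1}(X;\C/\Z(p))$ that lift $c_p^{\cD}(E_\rho)$. Our main result is the following.

\begin{theorem}\label{thm:main2}
Let $X$ be a compact connected K\"ahler manifold and $D$ a simple normal crossing divisor. If $\rho:\pi_1(X\setminus D)\to\GL_r(\C)$ has unipotent local monodromy, then
\[
\hat c_p(\rho)\in H^{2p-1}(X;\C/\Z(p))\quad\text{and}\quad c_p^{\cD}(E_\rho)\in H^{2p}_{\cD}(X,\Z(p))
\]
are torsion for every $p\geq2$.
\end{theorem}

For $p\geq 2$ we also identify $\hat c_p(\rho)$ with the Cheeger--Simons class of a patched connection on $E_\rho$ (Proposition \ref{prop:compare}). When $X$ is projective, the condition on the local monodromy can be relaxed.

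\begin{theorem}\label{thm:main3}
Let $X$ be a connected projective manifold, $D$ a simple normal crossing divisor, and $E$ a vector bundle with a flat connection having logarithmic poles along $D$. If the $\Q$-linear span of the eigenvalues of the residues does not contain $1$, then $c_p^{\cD}(E)$ is torsion for every $p\geq2$.
\end{theorem}

As an application, we obtain the parabolic form of \eqref{eq:reznikov} for every local system on $U$ (Corollary \ref{cor:parabolic}). Theorem \ref{thm:main2} applies in particular to the Gauss--Manin bundles of a semistable family, in every weight. For such bundles one expects vanishing even in rational Chow groups, as Esnault and Viehweg proved in weight one \cite{EV2}. We do not address that stronger question.

Several ingredients are taken from earlier work. The combination of rigidity, Borel's theorem and the vanishing of volume classes is Reznikov's. For smooth $D$, Iyer and Simpson \cite{IS2} map $X$ to $B\GL(F)^+$ by deforming $\rho$ near $D$ to an associated graded representation. They then treat the volume classes by hermitian $K$-theory and by Mochizuki's deformation to a variation of Hodge structure. Patched connections also come from their paper, following a suggestion of Deligne. Where components of $D$ cross, the filtrations attached to different strata need not be compatible, and we know of no earlier proof of the torsion property for arbitrary $D$. Our construction of $\kappa(\rho)$ involves no choice of filtration. Its naturality lets us treat the volume classes using only the circle action of Hitchin and Simpson \cite{Si1} and the finite energy pluriharmonic metrics of Jost and Zuo \cite{JZ}.

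Here is the plan of the paper. Section \ref{sec:prelim} fixes notation for logarithmic connections and presheaves of spectra. Section \ref{sec:secondary} reviews the secondary invariants of flat bundles. In Section \ref{sec:product} we compute the $K$-theory of local systems over a piece on which the pair $(X,D)$ is a product. In Section \ref{sec:local} we localize along the base and prove Theorems \ref{thm:main1} and \ref{thm:main2}. Section \ref{sec:general} contains the proof of Theorem \ref{thm:main3} and the parabolic statement.

\section{Preliminary}\label{sec:prelim}

This section collects the definitions used later. Throughout, $X$ is a compact connected K\"ahler manifold of dimension $n$, the divisor $D=\bigcup D_j$ has simple normal crossings, and $U=X\setminus D$. An \emph{adapted polydisc} is a coordinate polydisc $\Delta$ with $D\cap\Delta=\{z_1\cdots z_k=0\}$. Then $\pi_1(\Delta\setminus D)=\Z^k$ is generated by the meridians.

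Let $\Lambda\subset\C$ be a $\Q$-linear subspace with $1\notin\Lambda$. Consider a flat bundle on $U$ whose meridians act with eigenvalues in $\exp(2\pi i\Lambda)$. By \cite[II.5]{De}, it has a unique extension to a bundle $E$ on $X$ with a logarithmic connection $\nabla$ whose residues have eigenvalues in $\Lambda$. On an adapted polydisc, $E$ has a frame in which
\begin{equation}\label{eq:normal}
\nabla=d+\sum_{j=1}^k R_j\frac{dz_j}{z_j},
\end{equation}
where the $R_j$ are constant commuting matrices. The extension is a local construction, is exact as a functor, and commutes with duals. The \emph{canonical extension} $E_\rho$ is the case $\Lambda=0$.

The endomorphism $R_j$ is parallel, and is determined by the monodromy $\exp(-2\pi iR_j)$ of the meridian. Therefore the local endomorphisms belonging to $D_j$ glue to a parallel endomorphism $R_j$ on the $\varepsilon$-neighborhood $W_j$ of $D_j$, and $[R_j,R_l]=0$ on $W_j\cap W_l$. It suffices that every ball of radius $4\varepsilon$ lie in an adapted polydisc.

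Let $s_j$ be the canonical section of $\mathcal O(D_j)$, and choose a metric with $\ell_j=-\log|s_j|^2\geq1$. Let $\chi_j:X\to[0,1]$ be smooth, compactly supported in $W_j$, and equal to $1$ near $D_j$.

\begin{definition}\label{def:patched}
The \emph{patched connection} on $E$ is
\[
\nabla^\#=\nabla+\sum_j\chi_jR_j\,\partial\ell_j .
\]
\end{definition}

By \eqref{eq:normal}, this is a smooth connection on all of $X$. Its $(0,1)$-part is $\bar\partial$, and $\nabla^\#R_j=0$ on $W_j$. Its curvature satisfies
\begin{equation}\label{eq:curv}
\frac{i}{2\pi}(\nabla^\#)^2=-\sum_jR_j\tau_j,\qquad \tau_j=\frac1{2\pi i}\,d(\chi_j\partial\ell_j).
\end{equation}
Here $\tau_j$ extends smoothly over $D_j$ to a first Chern form of $\mathcal O(D_j)$ supported in $W_j$.

Next we consider families of representations. Let $\cR$ be the affine scheme of finite type over $\Q$ that parametrizes homomorphisms $\rho:\pi_1(U)\to\GL_r$ with $(\rho(\gamma)-1)^r=0$ for all meridians $\gamma$. We write $\rho\sim\rho'$ if $\rho$ and $\rho'$ lie in the same connected component of $\cR(\C)$. The components are the same for the Euclidean and the Zariski topology. Each of them contains a point defined over a number field. Any two points of a component are joined by a chain of images of smooth connected affine curves. We write $\rho^\dagger$ for the complex conjugate of the dual of $\rho$.

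Finally, let $\mathcal F$ be a presheaf of spectra on $X$. Its hypercohomology spectra $\bH(V;\mathcal F)$, for $V\subset X$ open, have the following properties (cf.\ \cite[\S1]{Th}, \cite{Ja}).
\begin{enumerate}
\item There is a natural map $\mathcal F(V)\to\bH(V;\mathcal F)$, and $\bH(-;\mathcal F)$ has Mayer--Vietoris sequences.
\item A map of presheaves that is an equivalence on all stalks induces equivalences on $\bH(V;-)$.
\item For the constant presheaf with value $\mathbf E$, the group $\pi_0\bH(V;\mathbf E)$ is the generalized cohomology group $\mathbf E^0(V)$.
\end{enumerate}
We write $\bK(\mathcal C)$ for the connective $K$-theory spectrum of an exact category $\mathcal C$, and $\bK(A)$ for that of a ring $A$. We put $K_A(V)=\bK(A)^0(V)$. A local system $L$ of finitely generated free $A$-modules on $V$ has a class $[L]\in K_A(V)$, given by its rank and its classifying map. Since $X$ is a finite complex, there is an isomorphism
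\begin{equation}\label{eq:components}
K_A(X)\otimes\Q\cong\bigoplus_{m\geq0}H^m(X;K_m(A)\otimes\Q),\qquad x\mapsto(x_m),
\end{equation}
which is natural in $X$ and with respect to maps of spectra.

\section{Secondary invariant associated to flat bundle}\label{sec:secondary}

In this section, we review the universal Chern--Simons class and the Borel regulator. All the results are known.

\subsection{Chern classes in Deligne cohomology}

Put $\Z(p)=(2\pi i)^p\Z$ and $\R(p)=(2\pi i)^p\R$. For $p\geq1$, the Deligne complex of a complex manifold is
\[
\Z(p)_{\cD}=[\Z(p)\to\mathcal O\to\Omega^1\to\cdots\to\Omega^{p-1}].
\]
The inclusion of constants gives $\iota:\C/\Z(p)[-1]\to\Z(p)_{\cD}$. This is a quasi-isomorphism on manifolds of dimension less than $p$.

On the compact K\"ahler manifold $X$, the kernel of $H^{2p}_{\cD}(X,\Z(p))\to H^{2p}(X;\Z(p))$ is the intermediate Jacobian
\[
J^p(X)=H^{2p-1}(X;\C)\big/\bigl(F^p+H^{2p-1}(X;\Z(p))\bigr).
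\]
The product of two classes in intermediate Jacobians is zero (cf.\ \cite[\S7]{EV1}). By the Hodge decomposition, $H^{2p-1}(X;\R(p))\cong H^{2p-1}(X;\C)/F^p$. Hence $\iota$ is injective on $H^{2p-1}(X;\R(p)/\Z(p))$.

Let $\bK^{\hol}$ be the presheaf on complex manifolds given by the $K$-theory of the exact category of holomorphic vector bundles. Its underlying presheaf of spaces is stalkwise equivalent to $\Z\times B\GL(\mathcal O)^+$. The universal Chern classes therefore define morphisms
\[
c^{\cD}_p:\Omega^\infty\bK^{\hol}\longrightarrow K(\Z(p)_{\cD},2p)
\]
in the homotopy category of presheaves with stalkwise equivalences (cf.\ \cite[\S2]{Gi}, \cite{Be}). They induce maps $\pi_0\bH(X;\bK^{\hol})\to H^{2p}_{\cD}(X,\Z(p))$, which send the class of a bundle to its usual Chern class.

\subsection{Universal Chern--Simons class}

Evaluating $c_p^{\cD}$ on the one-point manifold, we obtain the universal Chern--Simons class
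\[
\hat c_p\in H^{2p-1}(B\GL(\C)^+;\C/\Z(p)).
\]
Thus each $x\in K_\C(X)$ has a class $\hat c_p(x)\in H^{2p-1}(X;\C/\Z(p))$.

\begin{lemma}\label{lem:universal}
The classes $\hat c_p$ have the following properties.
\begin{enumerate}
\item The image of $x\in K_\C(X)$ in $\pi_0\bH(X;\bK^{\hol})$ has Chern class $\iota\hat c_p(x)$.
\item The map $x\mapsto\hat c_p(x)$ is additive modulo torsion. For $p\geq2$ it vanishes on local systems of rank one.
\item Let $A$ be the coordinate ring of a smooth connected affine complex curve $S$, and let $p\geq2$. The pullback of $\hat c_p$ to $B\GL(A)^+$ under evaluation at $s\in S$ does not depend on $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The point is the final complex manifold. So a morphism from a constant presheaf to a fibrant presheaf is determined by its value on the point. It follows that the composite of $\Omega^\infty\bK(\C)\to\Omega^\infty\bK^{\hol}$ with $c_p^{\cD}$ is $\iota\hat c_p$. This proves (1).

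In the Whitney formula for $\hat c_p(x+y)$, each mixed term is the cup product of one class with the Bockstein of another. A Bockstein of a $\C/\Z$-class on $X$ is torsion. Also, the universal class $c_p^{\cD}$ vanishes on $B\GL_1$ for $p\geq2$. This proves (2).

For (3), pull the universal class back to the simplicial complex manifold $S\times B_\bullet\GL(A)$, where $\GL(A)$ is discrete. Its components have dimension $1<p$, so we get a class in $H^{2p-1}(S\times B\GL(A);\C/\Z(p))$. The restrictions of this class to the slices $\{s\}\times B\GL(A)$ agree because $S$ is connected.
\end{proof}

\subsection{Borel regulator and volume class}

Let $p\geq2$. The Hurewicz map, the class $\hat c_p$ and the projection $\C/\Z(p)\to\C/\R(p)\cong\R$ define a homomorphism
\[
b_p:K_{2p-1}(\C)\to\R .
\]
It is a nonzero multiple of the Borel regulator (cf.\ \cite{Be,Bu}). The latter comes from an invariant form of degree $2p-1$ on $\GL_r(\C)/U(r)$. The automorphism $g\mapsto(g^*)^{-1}$ induces the geodesic symmetry of this space, which changes the sign of every invariant form of odd degree. Writing $\dagger$ for the induced involution of $K$-theory, we get
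\begin{equation}\label{eq:sign}
b_p\circ\dagger=-b_p .
\end{equation}

\begin{theorem}[Borel \cite{Bo}, see also \cite{Bu}]\label{thm:borel}
Let $F$ be a number field. Then $K_m(F)\otimes\Q=0$ for even $m\geq2$. For $p\geq2$, an element $y\in K_{2p-1}(F)\otimes\Q$ is zero if $b_p(\sigma_*y)=0$ for all embeddings $\sigma:F\to\C$.
\end{theorem}

\begin{definition}
The \emph{volume class} of $x\in K_\C(X)$ is $\vol_p(x)=b_p(x_{2p-1})\in H^{2p-1}(X;\R)$, where $x_{2p-1}$ is the component in \eqref{eq:components}.
\end{definition}

\section{The product case}\label{sec:product}

In this section, we treat an adapted polydisc, where the complement of $D$ is the product of a torus with a contractible space. The passage to $X$ is made in the next section.

Let $A$ be a field or a Dedekind domain. Let $\mathcal P_k(A)$ be the exact category of finitely generated projective $A$-modules with $k$ commuting unipotent automorphisms. Its exact sequences are those that are exact as sequences of $A$-modules.

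\begin{proposition}\label{prop:product}
The functor that equips a module with identity automorphisms induces an equivalence $\bK(A)\to\bK(\mathcal P_k(A))$.
\end{proposition}

\begin{proof}
Let $\mathcal M_k$ be the abelian category of all finitely generated $A$-modules with $k$ commuting unipotent automorphisms, and let $I\subset A[\Z^k]$ be the augmentation ideal. Every $M\in\mathcal M_k$ is annihilated by some $I^m$. The quotients of the finite filtration $I^jM$ lie in $\mathcal M_0$, which is closed in $\mathcal M_k$ under subobjects, quotients and finite sums. By d\'evissage \cite[\S5]{Qu}, the map $\bK(\mathcal M_0)\to\bK(\mathcal M_k)$ is an equivalence.

The module $M$ is a quotient of a finite sum of copies of $A[\Z^k]/I^m$, which is free of finite rank over $A$. The subcategory $\mathcal P_k(A)\subset\mathcal M_k$ is closed under extensions. It is also closed under subobjects, by our assumption on $A$. By the resolution theorem \cite[\S4]{Qu}, the map $\bK(\mathcal P_k(A))\to\bK(\mathcal M_k)$ is an equivalence. This holds for $k=0$ as well, and the proposition follows.
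\end{proof}

\section{Localization along the base}\label{sec:local}

In this section, we first define the localized $K$-theory and the class $\kappa(\rho)$. Next we show that its secondary invariants are constant under deformation, and that $\rho$ can be deformed to $\rho^\dagger$. Theorems \ref{thm:main1} and \ref{thm:main2} then follow.

\subsection{Localized $K$-theory}

Let $A$ be a field or a Dedekind domain. For an open set $V\subset X$, let $\cU_A(V)$ be the exact category of local systems of finitely generated projective $A$-modules on $V\setminus D$ whose monodromy is unipotent near every point of $V\cap D$. Restriction makes $V\mapsto\bK(\cU_A(V))$ a presheaf of spectra on $X$.

\begin{definition}[Localized $K$-theory]
We define
\[
K_{L,A}(X,D)=\pi_0\bH(X;\bK(\cU_A)).
\]
A representation $\rho\in\cR(A)$ is an object of $\cU_A(X)$. We denote by $[\rho]_L\in K_{L,A}(X,D)$ the image of its class in $K_0(\cU_A(X))$.
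\end{definition}

Constant local systems give a map from the constant presheaf $\bK(A)$ to $\bK(\cU_A)$, and hence a homomorphism $\phi:K_A(X)\to K_{L,A}(X,D)$.

\begin{theorem}\label{thm:phi}
The map $\phi$ is an isomorphism.
\end{theorem}

\begin{proof}
Let $x\in X$ lie on exactly $k$ components of $D$. The adapted polydiscs $\Delta$ centered at $x$ form a basis of neighborhoods of $x$. Each category $\cU_A(\Delta)$ is equivalent to $\mathcal P_k(A)$, and the restriction functors between them are equivalences. So the map on stalks at $x$ is the equivalence of Proposition \ref{prop:product}. Now apply properties (2) and (3) of hypercohomology.
\end{proof}

\begin{definition}
For $\rho\in\cR(A)$, we put $\kappa(\rho)=\phi^{-1}[\rho]_L\in K_A(X)$.
\end{definition}

\begin{lemma}\label{lem:natural}
The class $\kappa(\rho)$ has the following properties.
\begin{enumerate}
\item If $f:A\to A'$ is a homomorphism between rings of the above kind, then $\kappa(f\rho)=f_*\kappa(\rho)$.
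\item If $A=\C$, then $\kappa(\rho^\dagger)=\kappa(\rho)^\dagger$.
\item If $V\subset X$ is open and $\rho|_{V\setminus D}$ extends to a local system $L$ on $V$, then $\kappa(\rho)|_V=[L]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extension of scalars is exact on $\cU_A(V)$, since the stalks are projective. It commutes with restriction and preserves constant local systems. So it commutes with $\phi$, which gives (1).

The conjugate dual is a contravariant exact functor with the same two properties. It acts on $K$-theory through the natural equivalence $\bK(\mathcal C^{op})\simeq\bK(\mathcal C)$, normalized to fix objects and invert isomorphisms. On $B\GL(\C)^+$ this action is induced by $g\mapsto(g^*)^{-1}$. This gives (2).

For (3), use the natural map from the groupoid of objects of an exact category to its $K$-theory space. It sends the presheaf of groupoids of local systems with fiber $A^r$ on open subsets of $V$ to $\Omega^\infty\bK(\cU_A)$. On constant local systems it restricts to the standard map $B\GL_r(A)\to\Omega^\infty\bK(A)$. The constant presheaf $B\GL_r(A)$ is stalkwise equivalent to this presheaf of groupoids, and under the equivalence $L$ corresponds to its classifying map.
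\end{proof}

\subsection{Extended secondary invariants}

\begin{definition}
For $\rho\in\cR(\C)$, we put $\hat c_p(\rho)=\hat c_p(\kappa(\rho))$ and $\vol_p(\rho)=\vol_p(\kappa(\rho))$.
\end{definition}

By Lemma \ref{lem:natural}(3), the restriction of $\hat c_p(\rho)$ to $U$ is the usual class of the flat bundle.

\begin{proposition}\label{prop:lift}
We have $\iota\hat c_p(\rho)=c_p^{\cD}(E_\rho)$.
\end{proposition}

\begin{proof}
The canonical extension is an exact functor from $\cU_\C(V)$ to holomorphic bundles on $V$, and it commutes with restriction. It therefore defines a map of presheaves $\bK(\cU_\C)\to\bK^{\hol}$ on $X$, which sends $[\rho]_L$ to $[E_\rho]$. The canonical extension of a constant local system is the corresponding trivial bundle. Hence the composite $\bK(\C)\to\bK(\cU_\C)\to\bK^{\hol}$ is the standard map, and this map sends $\kappa(\rho)$ to $[E_\rho]$. Now use Lemma \ref{lem:universal}(1).
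\end{proof}

\begin{proposition}\label{prop:rigid}
If $\rho\sim\rho'$ and $p\geq2$, then $\hat c_p(\rho)=\hat c_p(\rho')$ and $\vol_p(\rho)=\vol_p(\rho')$.
\end{proposition}

\begin{proof}
It suffices to consider the members $\rho_s$ of a family $\rho_A\in\cR(A)$, where $A$ is the coordinate ring of a smooth connected affine curve $S$. By Lemma \ref{lem:natural}(1), the class $\kappa(\rho_s)$ is the image of $\kappa(\rho_A)$ under evaluation at $s$. By Lemma \ref{lem:universal}(3), neither $\hat c_p(\rho_s)$ nor the homomorphism $b_p\circ s_*:K_{2p-1}(A)\to\R$ depends on $s$. The second fact and the naturality of \eqref{eq:components} give the statement on $\vol_p$.
\end{proof}

\subsection{Deformation to the conjugate dual}

In this subsection, we use the K\"ahler hypothesis to prove the following.

\begin{proposition}\label{prop:dagger}
Every $\rho\in\cR(\C)$ satisfies $\rho\sim\rho^\dagger$.
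\end{proposition}

We need two lemmas. They are versions of results of Jost and Zuo \cite{JZ} and of Sampson \cite{Sa}, and we prove them in the form required here. Let $\omega_X$ be a K\"ahler form on $X$. For a large constant $C_0$, the form
\[
\omega=C_0\,\omega_X-i\sum_j\partial\bar\partial\log\ell_j
\]
is a complete K\"ahler metric of Poincar\'e type on $U$. It has finite volume, and satisfies $\omega\geq\omega_X$ and $|d\ell_j|_\omega\leq C\ell_j$.

A hermitian metric $h$ on a flat bundle over $U$ determines a decomposition $\nabla=\nabla^h+\psi$, with $\nabla^h$ unitary and $\psi$ self-adjoint. Up to a constant factor, $|\psi|$ equals $|\nabla h|_h$. The \emph{energy} of $h$ is $\int_U|\psi|^2\omega^n$, and $h$ is \emph{harmonic} if $(\nabla^h)^*\psi=0$. We write $\psi=\theta+\theta^*$ with $\theta$ of type $(1,0)$.

\begin{lemma}\label{lem:energy}
The flat bundle of any $\rho\in\cR(\C)$ has a metric of finite energy.
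\end{lemma}

\begin{proof}
Let $h_0$ be a smooth metric on $E_\rho$ over $X$, with norm $|\cdot|_0$. Put $y_j=\chi_j\ell_j$, and define on $U$
\[
|v|_h^2=\sum_a y^{2a}\,|R^av|_0^2,\qquad y^{2a}=\prod_jy_j^{2a_j},\quad R^a=\prod_jR_j^{a_j}.
\]
The sum runs over all multi-indices $a\geq0$, and is finite because the $R_j$ are nilpotent. A term with $a_j>0$ is understood to be zero outside $W_j$.

Let $e_j$ be the $j$-th unit multi-index. Replacing $a$ by $a+e_j$ shows that $|y_jR_jv|_h\leq|v|_h$. Since $|\chi_j\partial\ell_j|_\omega\leq Cy_j$, the difference $\nabla-\nabla^\#$ is bounded with respect to $h$ and $\omega$.

As $\nabla^\#R_j=0$, we have
\[
(\nabla^\#h)(v,v)=\sum_a d(y^{2a})\,|R^av|_0^2+\sum_ay^{2a}\,(\nabla^\#h_0)(R^av,R^av).
\]
The tensor $\nabla^\#h_0$ is smooth on $X$, so the second sum is at most $C|v|_h^2$. The function $\ell_j$ is bounded on the support of $d\chi_j$, so $|dy_j|_\omega\leq C(1+y_j)$. Therefore
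\[
|d(y^{2a})|_\omega\leq C\sum_{j:\,a_j>0}\bigl(y^{2a}+y^{2(a-e_j)}\bigr).
\]
Moreover $|R^av|_0\leq C|R^{a-e_j}v|_0$ on the support of $\chi_j$. Hence the first sum is also at most $C|v|_h^2$. Thus $|\nabla h|_h$ is bounded, and the energy is finite since $U$ has finite volume.
\end{proof}

\begin{lemma}\label{lem:circle}
Let $\rho\in\cR(\C)$ and let $h$ be a harmonic metric of finite energy. For every $t\in\C$ with $|t|=1$, the connection
\[
\nabla_t=\nabla^h+t\theta+\bar t\theta^*
\]
is flat and has unipotent local monodromy.
\end{lemma}

\begin{proof}
Write $\nabla^h=\partial_h+\bar\partial_h$ and $B=\bar\partial_h\theta$. Flatness of $\nabla$ means that
\begin{equation}\label{eq:flat}
(\nabla^h)^2=-\psi\wedge\psi,\qquad \partial_h\theta=0,\qquad B+\partial_h\theta^*=0.
\end{equation}
Given these equations, harmonicity says that the $(1,1)$-form $B$ is primitive. We claim that $B=0$ and $\theta\wedge\theta=0$. This is clear if $n=1$, so let $n\geq2$.

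From \eqref{eq:flat} we get $\partial_hB=\theta^2\wedge\theta^*-\theta^*\wedge\theta^2$, where $\theta^2=\theta\wedge\theta$. This gives the Siu--Sampson identity
\begin{align*}
d\bigl(\tr(B\wedge\theta^*)\wedge\omega^{n-2}\bigr)
&=\bigl(\tr(B\wedge B^*)-2\tr(\theta^2\wedge(\theta^2)^*)\bigr)\wedge\omega^{n-2}\\
&=-\bigl(a_1|B|^2+a_2|\theta^2|^2\bigr)\,\omega^n,
\end{align*}
where the constants $a_1,a_2$ are positive by the Hodge--Riemann relations. Multiply by $\eta^2$ for a compactly supported function $\eta$, integrate by parts, and apply the Cauchy--Schwarz inequality. We obtain
\[
\int_U\eta^2\bigl(|B|^2+|\theta^2|^2\bigr)\,\omega^n\leq C\int_U|d\eta|^2|\theta|^2\,\omega^n.
\]
Since $\omega$ is complete, we may let $\eta\to1$ with $\sup|d\eta|\to0$. This proves the claim. Now $\nabla^h\theta=0$ and $(\nabla^h)^2=-\theta\wedge\theta^*-\theta^*\wedge\theta$, so $\nabla_t$ is flat.

Near a point of $D_j$ that lies on no other component, write $z_1=e^{-u+i\varphi}$ and $z'=(z_2,\dots,z_n)$. There $\omega$ is quasi-isometric to $(du^2+d\varphi^2)/u^2+|dz'|^2$. Finiteness of the energy gives
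\[
\int_{z'}\int_{u_0}^\infty\int_0^{2\pi}|\theta(\partial_\varphi)|_h^2\,d\varphi\,du\,dz'<\infty .
\]
Hence there are circles $\gamma_m$, with $u$ and $z'$ constant, such that $\int_{\gamma_m}|\theta(\partial_\varphi)|_h\,d\varphi\to0$. The holonomies of $\nabla_t$ and of $\nabla_1=\nabla$ along $\gamma_m$ both differ from the unitary holonomy of $\nabla^h$ by an operator whose $h$-norm tends to zero. So the difference of their characteristic polynomials tends to zero. These polynomials do not depend on $m$, since the connections are flat and the $\gamma_m$ are freely homotopic. Thus they are equal, and the meridians of $D_j$ are unipotent for $\nabla_t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dagger}]
The relation $\sim$ is preserved by $\dagger$ and by direct sums. Conjugation by a one-parameter subgroup deforms $\rho$ within $\cR(\C)$ to its semisimplification, so we may assume that $\rho$ is irreducible. The path $\rho\otimes|\det\rho|^{-s/r}$, $0\leq s\leq1$, lies in $\cR(\C)$, so we may also assume that $|\det\rho|=1$.

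Then $\pi_1(U)$ acts on the symmetric space of hermitian metrics of determinant one. It fixes no point at infinity, because the stabilizer of such a point preserves a proper flag. Rescaling the metric of Lemma \ref{lem:energy} to have determinant one gives an equivariant map of finite energy to this space. By a theorem of Corlette \cite[\S2]{Co}, if the domain is complete and the action has no fixed point at infinity, then the existence of an equivariant map of finite energy implies that of a harmonic one of finite energy. Thus Lemma \ref{lem:circle} applies.

The monodromies of $\nabla_t$, for $t=e^{is}$ and $0\leq s\leq\pi$, form a continuous path in $\cR(\C)$ starting at $\rho$. It ends at the monodromy of $\nabla^h-\psi$. The metric $h$ identifies this connection with the conjugate dual of $\nabla$. So the end point is conjugate to $\rho^\dagger$, and the proposition follows since $\GL_r(\C)$ is connected.
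\end{proof}

\subsection{Torsion of the secondary invariants}

We can now prove the first two theorems of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Let $p\geq2$. For any $\rho'\in\cR(\C)$, Propositions \ref{prop:dagger} and \ref{prop:rigid} give $\vol_p(\rho')=\vol_p(\rho'^\dagger)$. On the other hand, Lemma \ref{lem:natural}(2) and \eqref{eq:sign} give $\vol_p(\rho'^\dagger)=-\vol_p(\rho')$. Hence
\begin{equation}\label{eq:volzero}
\vol_p(\rho')=0 .
\end{equation}

Put $x=\kappa(\rho)-[\det\rho]-(r-1)$. By Lemma \ref{lem:natural}(3), we have $[\det\rho]=\kappa(\det\rho)$. For an embedding $\sigma:F\to\C$, apply \eqref{eq:volzero} to $\sigma\rho$ and to $\sigma\det\rho$. By Lemma \ref{lem:natural}(1), we get $b_p(\sigma_*x_{2p-1})=0$. Evaluating on homology classes and using Theorem \ref{thm:borel}, we conclude that $x_m=0$ for all $m\geq2$.

The component $x_0$ is zero by a count of ranks. The group $H_1(X)$ is generated by loops $\gamma$ in $U$. By Lemma \ref{lem:natural}(3), the value of $x_1$ on such a loop is $[\rho(\gamma)]-[\det\rho(\gamma)]$, which is zero in $K_1(F)=F^\times$. So all components of $x$ vanish, and $x$ is torsion by \eqref{eq:components}.
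\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Choose $\rho'\sim\rho$ defined over a number field $F\subset\C$. By Proposition \ref{prop:rigid}, we have $\hat c_p(\rho)=\hat c_p(\rho')$. By Theorem \ref{thm:main1} and Lemma \ref{lem:natural}(1), the class $\kappa(\rho')\in K_\C(X)$ is a sum of classes of rank one local systems and a torsion class. Lemma \ref{lem:universal}(2) shows that $\hat c_p(\rho')$ is torsion. By Proposition \ref{prop:lift}, so is $c_p^{\cD}(E_\rho)$.
\end{proof}

It remains to compare $\hat c_p(\rho)$ with the differential geometric construction. The $R_j$ are commuting nilpotent endomorphisms, so the Chern forms of $\nabla^\#$ on $E_\rho$ vanish by \eqref{eq:curv}. Its Cheeger--Simons character \cite{CS} is therefore a class $\cs_p(\rho)\in H^{2p-1}(X;\C/\Z(p))$. Since the $(0,1)$-part of $\nabla^\#$ is $\bar\partial$, we have $\iota\cs_p(\rho)=c_p^{\cD}(E_\rho)$ (cf.\ \cite{DHZ,IS2}).

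\begin{proposition}\label{prop:compare}
For $p\geq2$ we have $\cs_p(\rho)=\hat c_p(\rho)$. In particular, $\cs_p(\rho)$ is torsion.
\end{proposition}

\begin{proof}
The patched connection of the dual representation $\rho^\vee$ is the dual connection. So $\cs_p(\rho^\vee)=(-1)^p\cs_p(\rho)$.

Next consider $\bar\rho$. If $e$ is a frame of $E_\rho$ as in \eqref{eq:normal}, then $\bar e\exp(-\sum\bar R_j\log|z_j|^2)$ is such a frame of $E_{\bar\rho}$. Hence $\exp(\sum\chi_j\ell_j\bar R_j)$ extends to a smooth isomorphism from the conjugate bundle $\overline{E_\rho}$ to $E_{\bar\rho}$. Under this isomorphism, both patched connections have the form $\overline\nabla+\sum\bar R_j\alpha_j$ on $U$, with scalar $1$-forms $\alpha_j$. The transgression form between them vanishes by nilpotency. So $\cs_p(\bar\rho)=\overline{\cs_p(\rho)}$.

Along a smooth path of representations in $\cR(\C)$, the bundles $E_\rho$ and their patched connections vary smoothly. Let $v\in H^{2p-1}(X;\C)$ be the derivative of $\cs_p$. The class $\iota\cs_p=\iota\hat c_p$ is constant by Proposition \ref{prop:rigid}, so $v\in F^p$. The conjugate path gives $\bar v\in F^p$. Since $F^p\cap\overline{F^p}=0$ in degree $2p-1$, we have $v=0$. Thus $\cs_p$ is constant on the components of $\cR(\C)$.

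Proposition \ref{prop:dagger} now gives $\cs_p(\rho)=(-1)^p\,\overline{\cs_p(\rho)}$. With respect to the splitting $\C/\Z(p)=\R(p)/\Z(p)\oplus\R(p-1)$, this says that the second component of $\cs_p(\rho)$ is zero. The same holds for the torsion class $\hat c_p(\rho)$. The two classes have the same image under $\iota$, which is injective on $H^{2p-1}(X;\R(p)/\Z(p))$.
\end{proof}

\section{For general logarithmic connection}\label{sec:general}

In this section, $X$ is projective, and slopes refer to a fixed ample class. We deduce Theorem \ref{thm:main3} and the parabolic statement from Theorem \ref{thm:main2}. Let $(E,\nabla)$ be as in Theorem \ref{thm:main3}, and let $\Lambda$ be the $\Q$-span of the eigenvalues of its residues. Then $\Lambda\cap\Q=0$, and Section \ref{sec:prelim} applies to $E$.

\begin{lemma}\label{lem:semistable}
The rational Chern classes of $E$ vanish, and $(E,\nabla)$ is slope semistable.
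\end{lemma}

\begin{proof}
Put $\Theta=-\sum R_j\tau_j$. Let $V\subset X$ be open, and let $E'\subset E|_V$ be a subbundle preserved by $\nabla$, and by each $R_j$ over $V\cap W_j$. By \eqref{eq:curv}, the form $\tr(\Theta^p|E')/p!$ represents $\ch_p(E')$. We show by induction on $p\geq1$ that it is exact, for all such $V$ and $E'$.

On each component $W$ of $V\cap W_j$, the function $\tr(R_j|E')$ is a constant in $\Lambda$. The form $\tau_j|_W$, extended by zero, is a first Chern form of $\mathcal O_V(D_j\cap W)$. So the periods of $\tr(\Theta|E')$ lie in $\Lambda$. They are also integers, hence zero.

For $p\geq2$, let $E'_{j,\alpha}$ be the generalized eigenbundles of $R_j$ on $E'|_{V\cap W_j}$. They are subbundles of the same kind. Since the $R_j$ commute,
\[
\tr(\Theta^p|E')=-\sum_j\sum_\alpha\alpha\,\tau_j\wedge\tr(\Theta^{p-1}|E'_{j,\alpha}).
\]
By induction, the last factor equals $d\beta_{j,\alpha}$ on $V\cap W_j$. The form $\tau_j\wedge\beta_{j,\alpha}$ extends by zero to $V$, so every term is exact.

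Finally, let $E'\subset E$ be a saturated subsheaf preserved by $\nabla$. The line bundle $\det E'$ has a logarithmic connection with residues $\alpha_j\in\Lambda$. By the residue formula, $\deg E'=-\sum\alpha_j\deg D_j$ lies in $\Lambda\cap\Q=0$.
\end{proof}

We quote three results from nonabelian Hodge theory. They are used only for Theorem \ref{thm:main3}.

\begin{theorem}\label{thm:nah}
The following statements hold on $(X,D)$.
\begin{enumerate}
\item \textup{(Simpson \cite{Si2} for curves, Langer \cite[\S5]{La1} in general.)} A slope semistable flat logarithmic connection has a Griffiths transverse filtration whose associated graded is a torsion-free, slope semistable logarithmic Higgs sheaf.
\item \textup{(Simpson \cite{Si1} for $D=\emptyset$, Langer \cite[\S2]{La2} in general.)} A torsion-free, slope semistable logarithmic Higgs sheaf with vanishing rational Chern classes has a filtration whose quotients are slope stable logarithmic Higgs bundles with vanishing rational Chern classes.
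\item \textup{(Mochizuki \cite[Theorem 1.4]{Mo2} and \cite{Mo1}.)} Let $G$ be a slope stable logarithmic Higgs bundle with vanishing rational Chern classes and nilpotent Higgs field. Then $G$ is the prolongation of a tame nilpotent harmonic bundle with trivial parabolic structure. The associated family prolongs to a holomorphic vector bundle $\mathcal G$ on $X\times\C$ such that $\mathcal G_0=G$, and such that $\mathcal G_z$ has a flat logarithmic connection with nilpotent residues for every $z\neq0$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
By Lemma \ref{lem:semistable}, part (1) of Theorem \ref{thm:nah} applies to $E$. The resulting graded Higgs sheaf has a nilpotent Higgs field, and has the same class as $E$ in $K_0(X)$. By Lemma \ref{lem:semistable} and part (2), we get $[E]=[G_1]+\dots+[G_m]$, where each $G_l$ is as in part (3).

Let $G$ be one of these bundles, and let $p\geq2$. For $z\neq0$ the bundle $\mathcal G_z$ is a canonical extension, so $c_p^{\cD}(\mathcal G_z)$ is torsion by Theorem \ref{thm:main2}. The map
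\[
\C\to J^p(X),\qquad z\mapsto c_p^{\cD}(\mathcal G_z)-c_p^{\cD}(\mathcal G_0),
\]
is holomorphic and takes only countably many values. It is therefore zero, and $c_p^{\cD}(G)$ is torsion.

A nonzero multiple of each $c_1^{\cD}(G_l)$ lies in $J^1(X)$, so any product of two such classes is torsion. The Whitney formula now shows that $c_p^{\cD}(E)$ is torsion.
\end{proof}

Now let $\rho:\pi_1(U)\to\GL_r(\C)$ be arbitrary. Fix a $\Q$-linear map $\lambda:\C\to\Q$ with $\lambda(1)=1$. To an eigenvalue $e^{-2\pi i\alpha}$ of a meridian we assign the parabolic weight $\lambda(\alpha)\in\Q/\Z$. Let $N$ be a common denominator of the weights. By \cite[Theorem 17]{Ka}, there is a finite cover $\pi:Y\to X$ such that $Y$ is smooth, $\pi^{-1}(D)$ has simple normal crossings, and all ramification indices along it are divisible by $N$. The meridians act in $\pi^*\rho$ with eigenvalues in $\exp(2\pi i\ker\lambda)$. So $\pi^*\rho$ has a unique logarithmic extension $E_\lambda$ whose residues have eigenvalues in $\ker\lambda$. The parabolic Chern character for these weights is
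\[
\ch^{\mathrm{par}}_p(\rho,\lambda)=\frac1{\deg\pi}\,\pi_*\ch_p^{\cD}(E_\lambda)\in H^{2p}_{\cD}(X,\Q(p)).
\]
If the local monodromy is quasi-unipotent, then the weights do not depend on $\lambda$, and this is the Chern character of the parabolic bundle considered in \cite{IS1,IS3}.

\begin{corollary}\label{cor:parabolic}
For every $\rho$, every $\lambda$ and every $p\geq2$, we have $\ch_p^{\mathrm{par}}(\rho,\lambda)=0$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main3}, the classes $c_q^{\cD}(E_\lambda)$ with $q\geq2$ are torsion. By Lemma \ref{lem:semistable}, a nonzero multiple of $c_1^{\cD}(E_\lambda)$ lies in $J^1(Y)$, so its square is torsion as well. Hence $\ch_p^{\cD}(E_\lambda)=0$.
\end{proof}

In the quasi-unipotent case $E_\lambda$ is a canonical extension. Thus this case, which is the one proposed by Iyer and Simpson, follows from Theorem \ref{thm:main2} without Theorem \ref{thm:nah}.

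\end{document}
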